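\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\supp}{\mathop{\rm supp}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\sc Topological invariance of the Godbillon-Vey class}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{abstract}
We prove that the Godbillon-Vey class of a codimension one foliation of
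class $C^2$ is preserved by every homeomorphism that takes leaves to
leaves. No regularity is asked of the homeomorphism. Of the foliations
we need only that their holonomy have Lipschitz derivative, a condition
which, by examples of Hurder and Katok, cannot be relaxed to the
Zygmund class. The proof exhibits the difference of the two
Godbillon-Vey cocycles as a limit of explicit coboundaries, built from
the projectively invariant measures that the two differentiable
structures define on triples of points. It follows that the
Bott-Thurston class of a group of circle diffeomorphisms, and the
equivariant classes underlying the Connes-Moscovici characteristic map
in codimension one, depend only on the topological action.
\end{abstract}

\newpage

\centerline{\bf Introduction}
\medskip

The characteristic map of Connes and Moscovici \cite{CM1} turns
Gelfand-Fuchs classes into cyclic cocycles on the convolution algebra
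of a groupoid of diffeomorphisms. By their van Est theorem \cite{CM2},
these classes make up the whole differentiable periodic cyclic
cohomology of the groupoid of germs. The cocycles are written with first and
second derivatives, and it is natural to ask whether the classes
remember the differentiable structure. For the Pontryagin classes,
which are the ones that enter the transverse index formula \cite{PR},
the model answer is Novikov's theorem \cite{No}: they do not. For the
secondary classes the question has remained open in the very first
case, that of the Godbillon-Vey class of a codimension one foliation
\cite{GV}; see the surveys \cite{G2}, \cite{Hu}.

The known results point in both directions. Raby \cite{R} proved that
the class is invariant under $C^1$-diffeomorphisms, and Natsume
\cite{Na} obtained the counterpart in $K$-theory. Hurder and Katok
\cite{HK} extended the invariance to homeomorphisms which, with their
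inverses, are transversely absolutely continuous. But a conjugacy
between two real analytic foliations can be singular, as happens for
the stable foliations of two different hyperbolic surfaces of the same
genus. Moreover the class can be defined below $C^2$, and there it is
known \emph{not} to be a topological invariant, neither for piecewise
$C^2$ foliations (Ghys \cite{G1}) nor for foliations whose holonomy has
its derivative in the Zygmund class (\cite{Mi}, \cite{HK}).

Our main result, Theorem~\ref{main}, settles the question. If $\Fc$ and
$\Fc'$ are codimension one foliations of class $C^2$, on manifolds $M$
and $M'$ of any dimension, compact or not, and if $h:M\to M'$ is a
homeomorphism taking leaves onto leaves, then
$$
h^*\,\GV(\Fc')=\GV(\Fc)\qquad\hbox{in }H^3(M;\Rb).
$$
The same holds in transverse class $C^{1,1}$. We make no claim in
higher codimension.

The device that replaces the derivative of $h$ is a measure on
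sextuples of points of a transversal. A coordinate $x$ gives the
measure
$$
\frac{dx_1\,dx_2\,dx_3}{(x_2-x_1)(x_3-x_2)(x_3-x_1)}
$$
on triples. It is the Haar measure of $PSL(2,\Rb)$, that is, the
Godbillon-Vey form of Roussarie's example \cite{GV}. The triples that
interlace a given triple have a total mass which depends neither on
the triple nor on the coordinate. We multiply the measures of two
unrelated coordinates and restrict the product to interlacing pairs of
triples. The failure of this product to be invariant under holonomy
concentrates at small scales, where it produces the two Godbillon-Vey
cocycles, with the same universal factor and opposite signs.

The idea of comparing two volumes by pairing invariant measures on
simplices comes from the smearing argument of Gromov and Thurston
\cite[Ch.~6]{T}, and from its use for couplings by Bader, Furman and
Sauer \cite{BFS}. That the distortion of cross-ratios is what separates
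$C^2$ from the Zygmund class is a theme of \cite{HK}.

\section{The Godbillon-Vey cocycle}

This section puts the Godbillon-Vey class in a complex which depends
only on the topological foliation, and gives a criterion for two such
classes to be equal.

The leaves will play no role, so we allow $M$ to be any space covered
by \emph{boxes} $P\times T$, with $T$ an open interval and $P$
connected and locally connected, such that changes of boxes locally
preserve the plaques $P\times\{t\}$. This is a foliation $\Fc$ of
codimension one. A \emph{transverse coordinate} on an open set is a
real function which is locally a continuous injective function of
$t\in T$. Two such coordinates are \emph{$C^{1,1}$-related} if locally
they differ by a $C^1$-diffeomorphism with Lipschitz derivative. A
\emph{transverse $C^{1,1}$-structure} is an open cover $\{U_i\}$ of $M$
with $C^{1,1}$-related transverse coordinates $x^i$ on $U_i$. It
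defines the cocycle
\begin{equation}\label{u}
u_{ij}=\log\left|\frac{dx^j}{dx^i}\right| ,\qquad u_{ij}+u_{jk}=u_{ik}.
\end{equation}

Let $\Bc$ be the sheaf of functions on $M$ which are locally continuous
functions of bounded variation of $t$, and let $\Mc=\Bc/\Rb$. Once the
transversal is oriented, $\Mc$ is the sheaf of transverse signed Radon
measures without atoms. Neither sheaf involves a differentiable
structure. The exact sequence
\begin{equation}\label{seq}
0\longrightarrow\Rb\longrightarrow\Bc\stackrel{d}{\longrightarrow}\Mc
\longrightarrow 0
\end{equation}
has a connecting homomorphism $\partial:H^2(M;\Mc)\to H^3(M;\Rb)$. For
\v Cech $1$-cochains we write
$(\delta\Theta)_{ijk}=\Theta_{jk}-\Theta_{ik}+\Theta_{ij}$.

\begin{definition}\label{defgv}
The {\em Godbillon-Vey class} of a transverse $C^{1,1}$-structure is
the image under $\partial$ of the class of the \v Cech $2$-cocycle
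$u_{jk}\,du_{ij}$.
\end{definition}

Up to a universal sign this is the usual class, in the form given to it
by Bott and Thurston \cite{Bo}. Indeed, let a smooth foliation be
defined by $\omega=e^{f_i}dx^i$, with $d\omega=\eta\wedge\omega$. Then
$\theta_i=\eta-df_i$ is a multiple of $dx^i$, and
$\theta_j-\theta_i=du_{ij}$. The passage from de Rham to \v Cech
cohomology reads
$$
\eta\wedge d\eta=d(f_i\,d\eta),\qquad
(f_i-f_j)\,d\eta=d(u_{ij}\theta_i),\qquad
\delta(u_{ij}\theta_i)=u_{jk}\,du_{ij}.
$$

We shall need to pass to a limit in cochains. Suppose $\Fc$ is
transversely oriented and fix a transverse $C^{1,1}$-structure. Call a
sequence $\mu_n$ of non-atomic measures on an open transversal interval
\emph{null} if $\mu_n(f)\to0$ for every compactly supported Lipschitz
function $f$ of the coordinate. Let $\Mc^\sharp$ be the sheaf
associated to sequences of non-atomic measures modulo null sequences.
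Constant sequences give a map $\Mc\to\Mc^\sharp$.

\begin{lemma}\label{crit}
If $\gamma\in H^2(M;\Mc)$ has zero image in $H^2(M;\Mc^\sharp)$, then
$\partial\gamma=0$.
\end{lemma}

\pf Call a sequence $F_n$ of sections of $\Bc$ over a box null if
$\int F_n\psi\,dx\to0$ for every bounded Borel function $\psi$ with
compact support. Let $\Bc^\sharp$ be the sheaf associated to sequences
modulo null ones, and let $\Rb^\sharp$ be the vector space of real
sequences modulo those that tend to $0$. We claim that
$$
0\longrightarrow\Rb^\sharp\longrightarrow\Bc^\sharp
\stackrel{d}{\longrightarrow}\Mc^\sharp\longrightarrow0
$$
is exact. Since $\int f\,dF_n=-\int F_nf'\,dx$, the map $d$ is well
defined, and only exactness in the middle needs an argument. Suppose
$dF_n$ is null. Fix $\psi_0$ of integral $1$ and put
$c_n=\int F_n\psi_0\,dx$. For any $\psi$, the function
$\psi-(\int\psi\,dx)\psi_0$ is the derivative of a compactly supported
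Lipschitz function $f$, and
$\int(F_n-c_n)\psi\,dx=-\int f\,dF_n\to0$. So $F_n-c_n$ is null.

The sequence (\ref{seq}) maps to this one. Hence $\partial\gamma$ has
zero image in $H^3(M;\Rb^\sharp)$. As $\Rb$ is a direct summand of
$\Rb^\sharp$, we get $\partial\gamma=0$. \fin

\section{The measure on interlacing triples}

Here we work on a single compact oriented interval $J=[J_-,J_+]$. A
\emph{coordinate} is an increasing homeomorphism $x$ of $J$ onto a real
interval, and we write $x_{st}=x(t)-x(s)$. Two coordinates $x$ and $y$
are given, with no relation assumed between them.

For $p<q<r$ put
\begin{equation}\label{lambda}
\lambda(p)=\lambda(p;q,r)=\log\frac{x_{pr}}{x_{pq}} .
\end{equation}
This is a positive increasing function of $p$. Let $d\lambda$ be the
measure on $[J_-,q)$ which gives $[J_-,w]$ the mass $\lambda(w)$. It has
an atom at $J_-$, which stands for the half-line to the left of $x(J)$.

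\begin{definition}\label{ab}
On triples $J_-\le p<q<r\le J_+$ we set
$$
\alpha=\frac{dx(q)\,dx(r)}{x_{qr}^{\,2}}\;d\lambda(p).
$$
On triples $J_-\le a<b<c\le J_+$ we set
$$
\beta=\frac{dy(a)\,dy(b)}{y_{ab}^{\,2}}\;d\mu(c),
$$
where $d\mu$ gives $[w,J_+]$ the mass $\log(y_{aw}/y_{bw})$ for $w>b$.
We denote by $\alpha\beta$ the restriction of the product measure to
the set of {\em interlacing triples}
$$
\Sc=\{\,J_-\le p<a<q<b<r<c\le J_+\,\}.
$$
\end{definition}

Away from the atom at $p=J_-$ one has
\begin{equation}\label{alpha}
\alpha=\frac{dx(p)\,dx(q)\,dx(r)}{x_{pq}\,x_{qr}\,x_{pr}}
=\frac{dx(p)\,dx(q)}{x_{pq}^{\,2}}\;d\theta(r),
\qquad \theta(r)=\log\frac{x_{qr}}{x_{pr}} .
\end{equation}
Reversing the orientation of $J$ and replacing $(x,y)$ by $(-y,-x)$
preserves $\Sc$, and exchanges $(p,q,r)$ with $(c,b,a)$ and $\alpha$
with $\beta$. We call this the \emph{mirror symmetry}.

\begin{lemma}\label{arcs}
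For fixed $p<q<r<J_+$, the triples $(a,b,c)$ that interlace $(p,q,r)$
have $\beta$-measure
$$
P(p,q,r)=L\!\left(y_{pq}/y_{pr}\right),
$$
where $L$ is a universal continuous increasing function on $[0,1]$,
with $L(0)=0$ and $L(1)=\pi^2/3$.
\end{lemma}

\pf Affine changes of $y$ leave $\beta$ unchanged, so we may take
$y(q)=0$ and $y(r)=1$. Then $y(p)=-t/(1-t)$ with $t=y_{pq}/y_{pr}$.
Integrating out $c$ gives
$$
L(t)=\int_0^1\!\int_{-t/(1-t)}^0
\log\frac{1-a}{1-b}\;\frac{da\,db}{(b-a)^2}.
$$
The integrand is positive. An integration by parts in $a$ gives
$$
L(1)=\int_0^1\left(-\frac{\log(1-b)}{b}-\frac{\log b}{1-b}\right)db
=\frac{\pi^2}{3}. \eqno\Box
$$
\medskip

The function $L$ is twice the Rogers dilogarithm. What matters is that
$L(1)$ is finite and does not depend on $y$.

Next we record how $\alpha$ changes with the coordinate. Let
$\tilde x$ be $C^{1,1}$-related to $x$, and let $\tilde\alpha$ be its
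measure. Put $u=\log(d\tilde x/dx)$, $u'=du/dx$, and
\begin{equation}\label{mk}
m(s,t)=\log\frac{\tilde x_{st}}{x_{st}},\qquad
\kappa(s,t)=u(s)+u(t)-2m(s,t),
\end{equation}
with $m(s,s)=u(s)$. Thus
\begin{equation}\label{liou}
\frac{d\tilde x(s)\,d\tilde x(t)}{\tilde x_{st}^{\,2}}
=e^{\kappa(s,t)}\,\frac{dx(s)\,dx(t)}{x_{st}^{\,2}} .
\end{equation}
From now on $C$ denotes a constant that may depend on the coordinates
and on a test function, but not on the points or on the cutoff
parameter $\ve$ introduced below.

\begin{lemma}\label{change}
\begin{itemize}
\item[(a)] For all $w,q,t\in J$, both $|m(w,t)-m(w,q)|$ and
$|\kappa(q,t)|$ are at most $C|x_{qt}|$.
\item[(b)] Let $u$ be differentiable at an interior point $q$. Then
$\kappa(q,t)=o(x_{qt})$ as $t\to q$, and
$$
m(w,t)-m(w,q)=\left(\tfrac12u'(q)+o(1)\right)x_{qt}
$$
as $w$ and $t$ tend to $q$ from opposite sides.
\item[(c)] One has $|\tilde\alpha-\alpha|\le C\,x_{pr}\,\alpha$.
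Likewise, a $C^{1,1}$ change of $y$ gives
$|\tilde\beta-\beta|\le C\,y_{ac}\,\beta$.
\end{itemize}
\end{lemma}

\pf Identify $J$ with $x(J)$ and write $\tilde x=g(x)$. Then
$e^{m(s,t)}$ is the mean value $G(s,t)$ of $g'$ between $s$ and $t$.
This function is Lipschitz and bounded away from $0$, whence (a).

At a point $q$ as in (b) one has
$G(q,t)=g'(q)+\frac12g''(q)(t-q)+o(t-q)$, which gives the assertion on
$\kappa$. If $q$ lies between $w$ and $t$, then
$$
G(w,t)-G(w,q)=\frac{t-q}{t-w}\,\bigl(G(q,t)-G(q,w)\bigr).
$$
The last factor is $\frac12g''(q)(t-w)+o(t-w)$, because
$|t-q|+|w-q|=|t-w|$. This proves (b).

Away from the atom, $\tilde\alpha/\alpha$ is the exponential of
$\frac12(\kappa(p,q)+\kappa(q,r)+\kappa(p,r))$, and (c) follows from
(a). On the atom the ratio is
$e^{\kappa(q,r)}\tilde\lambda(p)/\lambda(p)$ with $p=J_-$. Since
$\lambda(p)\ge x_{qr}/x_{pr}$, we have
$$
|\tilde\lambda(p)-\lambda(p)|=|m(p,r)-m(p,q)|\le C\,x_{qr}
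\le C\,x_{pr}\,\lambda(p).
$$
The statement on $\beta$ is the mirror image. \fin

The measure $\alpha\beta$ has infinite mass near the diagonal. The
following bound, valid for any two coordinates, will control all the
error terms.

\begin{lemma}\label{integ}
$\displaystyle\int_{\Sc}x_{pr}\,y_{ac}\;\alpha\beta<\infty$.
\end{lemma}

\pf We may rescale so that $x(J)$ and $y(J)$ have length $1$. Put
$X=x_{J_-q}$ and $h=x_{qr}$. In the integral of $x_{pr}\,d\lambda(p)$
over $[J_-,a)$, the diffuse part contributes $h\log(X/x_{aq})$. The
atom contributes $(X+h)\log(1+h/X)\le h+h\log(1+h/X)$. As $X+h\le1$,
$$
\int_{[J_-,a)}x_{pr}\,d\lambda(p)\le x_{qr}\,\log\frac{e}{x_{aq}} .
$$
With the mirror estimate for $c$, this bounds our integral by
$$
\int_{a<q<b<r}\log\frac{e}{x_{aq}}\;\log\frac{e}{y_{br}}\;\;
\frac{dx(q)\,dx(r)}{x_{qr}}\;\frac{dy(a)\,dy(b)}{y_{ab}} .
$$
The product of the two logarithms is at most the sum of their squares.
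By mirror symmetry it suffices to treat $\log^2(e/x_{aq})$. For fixed
$a<b$, the integral over $r$ and $q$ is at most
$$
\int_a^b\log^2\frac{e}{x_{aq}}\;\log\frac{1}{x_{qb}}\;dx(q)
\le C\,x_{ab}\,\log^3\frac{e}{x_{ab}}\le C\,x_{ab}^{1/2}.
$$
Now use $a$ and $\ell=y_{ab}$ as variables. For fixed $\ell$, a point
of $J$ lies in $(a,b)$ only for a set of $a$ of $y$-length at most
$\ell$. So $\int x_{ab}\,dy(a)\le\ell$ by Fubini, and
$\int x_{ab}^{1/2}\,dy(a)\le\ell^{1/2}$ by Cauchy-Schwarz. We are left
with $\int_0^1\ell^{-1/2}\,d\ell$, which is finite. \fin

\section{Construction of the transgression cochain}

We now cut off $\alpha\beta$ at a small scale, and show that the
dependence of the result on the coordinates transgresses the
difference of the two Godbillon-Vey cocycles.

Let $J$ carry a family of pairs of coordinates $(x^i,y^i)$. The $x^i$
are $C^{1,1}$-related to one another, and so are the $y^i$. Let
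$\alpha^i$ and $\beta^i$ be their measures, and put
$$
u_{ij}=\log\frac{dx^j}{dx^i},\qquad v_{ij}=\log\frac{dy^j}{dy^i}.
$$
For $\ve>0$, let $A^i$ and $B^i$ be the characteristic functions of the
subsets
$$
\{x^i_{pq}>\ve,\ x^i_{qr}>\ve\}\qquad\hbox{and}\qquad
\{y^i_{ab}>\ve,\ y^i_{bc}>\ve\}
$$
of $\Sc$. Both tend to $1$ at every point of $\Sc$ as $\ve\to0$. The
measure $A^i\alpha^j$ on triples is finite, so $A^i\alpha^j\beta^k$ is
finite by Lemma~\ref{arcs}. By symmetry so is $B^i\alpha^j\beta^k$.

\begin{proposition}\label{limit}
Let $f$ be continuous, with support in the interior of $J$. If $\beta$
is the measure of any coordinate $y$, then
\begin{equation}\label{limA}
\lim_{\ve\to0}\int_{\Sc}f(q)\,(A^k-A^j)\,(\alpha^j-\alpha^i)\,\beta
=\frac{\pi^2}{6}\int_J f\,u_{jk}\,du_{ij}.
\end{equation}
If $\alpha$ is the measure of any coordinate $x$, then
\begin{equation}\label{limB}
\lim_{\ve\to0}\int_{\Sc}f(b)\,(B^k-B^j)\,\alpha\,(\beta^j-\beta^i)
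=-\frac{\pi^2}{6}\int_J f\,v_{jk}\,dv_{ij}.
\end{equation}
\end{proposition}

\pf The second formula is the mirror image of the first, the sign
arising because the Stieltjes measure $dv_{ij}$ changes sign with the
orientation of $J$. We prove (\ref{limA}). Write $x=x^i$ and
$u=u_{ij}$, and let $m$ and $\kappa$ be given by (\ref{mk}) with
$\tilde x=x^j$.

By Lemma~\ref{arcs}, integrating out $(a,b,c)$ replaces $\beta$ by the
weight $P(p,q,r)$. This weight is continuous, lies between $0$ and
$\pi^2/3$, and is decreasing in $p$ and in $r$. We shall use its
monotonicity through the following case of Fubini's theorem. If $P$ is
continuous, non-negative and decreasing on $[s,t]$, there is a positive
measure $\nu$ on $[s,t]$ with $\nu([w,t])=P(w)$ for all $w$, and every
finite signed measure $\sigma$ on $[s,t]$ satisfies
\begin{equation}\label{abel}
\int_{[s,t]}P\,d\sigma=\int_{[s,t]}\sigma([s,w])\,d\nu(w).
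\end{equation}

For $q\in\supp f$ and $\ve$ small, let $q_j^\pm$ be the points with
$x^j(q_j^\pm)=x^j(q)\pm\ve$. Then $A^j=A^j_-A^j_+$, where $A^j_-$ and
$A^j_+$ are the characteristic functions of $p<q_j^-$ and of $r>q_j^+$.
According to the decomposition
$$
A^k-A^j=A^j_-\,(A^k_+-A^j_+)+(A^k_--A^j_-)\,A^k_+ ,
$$
the integral in (\ref{limA}) equals
$\int f(q)\bigl(I_\ve(q)+I'_\ve(q)\bigr)dx(q)$. We will show that
$I_\ve$ and $I'_\ve$ are bounded uniformly in $\ve$ and in
$q\in\supp f$, and that
\begin{equation}\label{ptw}
I_\ve(q)\longrightarrow\frac{\pi^2}{6}\,u_{jk}(q)\,u'(q),\qquad
I'_\ve(q)\longrightarrow0
\end{equation}
at every $q$ where $u$ is differentiable. Since $u$ is Lipschitz,
(\ref{limA}) will follow by dominated convergence.

\smallskip
\emph{The first term.} By Definition~\ref{ab} and (\ref{liou}),
\begin{align*}
I_\ve(q)&=\int (A^k_+-A^j_+)\,\frac{Q(q,r)}{x_{qr}}\,
\frac{dx(r)}{x_{qr}},\\
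Q(q,r)&=\int_{[J_-,q_j^-]}P\;
\bigl(e^{\kappa(q,r)}d\lambda^j-d\lambda^i\bigr).
\end{align*}
Only points $r$ between $q_j^+$ and $q_k^+$ occur. For these $x_{qr}$
is comparable to $\ve$, so $\lambda^j(q_j^-)=\log(1+x^j_{qr}/\ve)$ is
bounded. Therefore replacing $e^{\kappa}$ by $1$ changes $Q$ by
$O(|\kappa(q,r)|)$. Applying (\ref{abel}) in the variable $p$ gives
$$
Q(q,r)=\int_{[J_-,q_j^-]}\bigl(m(w,r)-m(w,q)\bigr)\,d\nu(w)
+O(|\kappa(q,r)|).
$$
The mass of $\nu$ is at most $\pi^2/3$, so $Q/x_{qr}$ is bounded by
Lemma~\ref{change}(a). Now fix $q$ and $w<q$, and let $\ve\to0$. Then
$r\to q$, hence $y_{wq}/y_{wr}\to1$, and
$$
\nu([w,q_j^-])=P(w,q,r)\longrightarrow\frac{\pi^2}{3}.
$$
So the measures $\nu$ concentrate at $q$ with total mass tending to
$\pi^2/3$, uniformly in the points $r$ that occur. By
Lemma~\ref{change}(b), $Q/x_{qr}$ tends to $\frac{\pi^2}{6}u'(q)$,
again uniformly in $r$. Finally, $A^k_+-A^j_+$ has constant sign as a
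function of $r$, and
$$
\int(A^k_+-A^j_+)\,\frac{dx(r)}{x_{qr}}
=\log\frac{x(q_j^+)-x(q)}{x(q_k^+)-x(q)}
$$
is bounded and tends to $u_{jk}(q)$. This proves the assertions on
$I_\ve$.

\smallskip
\emph{The second term.} Here $p$ lies between $q_j^-$ and $q_k^-$. So
$x_{pq}$ is comparable to $\ve$, and the atom at $J_-$ does not occur.
By (\ref{alpha}) and (\ref{liou}),
\begin{align*}
I'_\ve(q)&=\int (A^k_--A^j_-)\,\frac{Q'(p,q)}{x_{pq}}\,
\frac{dx(p)}{x_{pq}},\\
Q'(p,q)&=\int_{[q_k^+,J_+]}P\;
\bigl(e^{\kappa(p,q)}d\theta^j-d\theta^i\bigr).
\end{align*}
The mass of $d\theta^j$ on this interval is at most
$|\theta^j(q_k^+)|$, which is bounded. Put
$\Delta(w)=\theta^j(w)-\theta^i(w)=m(w,q)-m(w,p)$. Applying
(\ref{abel}) in the variable $r$ gives
$$
Q'(p,q)=\int_{[q_k^+,J_+]}\bigl(\Delta(w)-\Delta(q_k^+)\bigr)\,d\nu(w)
+O(|\kappa(p,q)|).
$$
As before, $Q'/x_{pq}$ is bounded. For fixed $q$ and $w>q$ we now have
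$\nu([w,J_+])=P(p,q,w)\to0$, since $y_{pq}/y_{pw}\to0$. So only points
$w$ close to $q$ contribute in the limit. For these,
Lemma~\ref{change}(b) shows that $\Delta(w)$ and $\Delta(q_k^+)$ are
both $(\frac12u'(q)+o(1))\,x_{pq}$, and their leading terms cancel.
Hence $Q'/x_{pq}\to0$, uniformly in $p$. As
$\int|A^k_--A^j_-|\,dx(p)/x_{pq}$ is bounded, (\ref{ptw}) is proved.
\fin

\begin{definition}\label{theta}
The {\em transgression cochain} is the family of measures on $J$ given
by
\begin{equation}\label{Theta}
\Theta^\ve_{ij}(f)=\int_{\Sc}f(q)\,\Bigl[(A^j-A^i)\,\alpha^i\beta^i
+(A^j-B^j)\,\alpha^i\,(\beta^j-\beta^i)\Bigr].
\end{equation}
\end{definition}

Each monomial contains a cutoff, so $\Theta^\ve_{ij}$ is a finite
measure. It has no atoms, because each set $\{q={\rm const}\}$ has
$\alpha^i$-measure zero.

\begin{proposition}\label{cob}
Let $f$ be a Lipschitz function of $x^i$ with support in the interior
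of $J$. Then
$$
\lim_{\ve\to0}\,(\delta\Theta^\ve)_{ijk}(f)
=\frac{\pi^2}{6}\int_J f\,\bigl(u_{jk}\,du_{ij}-v_{jk}\,dv_{ij}\bigr).
$$
\end{proposition}

\pf In terms of cup products in the indices, the bracket in
(\ref{Theta}) is
$\alpha\cup\beta\cup\delta A+\alpha\cup\delta\beta\cup(A-B)$. By the
Leibniz rule its coboundary is
$$
\delta\alpha\cup\beta\cup\delta A+\alpha\cup\delta\beta\cup\delta B
+\delta\alpha\cup\delta\beta\cup(A-B).
$$
In other words,
\begin{align}
(\delta\Theta^\ve)_{ijk}(f)
={}&\int_{\Sc}f(q)\,(A^k-A^j)\,(\alpha^j-\alpha^i)\,\beta^j
\label{t1}\\
&+\int_{\Sc}f(q)\,(B^k-B^j)\,\alpha^i\,(\beta^j-\beta^i)
\label{t2}\\
&+\int_{\Sc}f(q)\,(A^k-B^k)\,(\alpha^j-\alpha^i)\,(\beta^k-\beta^j).
\label{t3}
\end{align}
The limit of (\ref{t1}) is given by (\ref{limA}).

By Lemma~\ref{change}(c), the integrand in (\ref{t3}) is dominated by
$C\,x^i_{pr}\,y^i_{ac}\,\alpha^i\beta^i$, a finite measure by
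Lemma~\ref{integ}. Since $A^k-B^k\to0$ pointwise, (\ref{t3}) tends to
$0$.

In (\ref{t2}) we may replace $f(q)$ by $f(b)$. Indeed
$|f(q)-f(b)|\le C\,x^i_{pr}$, so the difference is dominated by the
same finite measure, and $B^k-B^j\to0$ pointwise. The limit of
(\ref{t2}) is therefore given by (\ref{limB}). \fin

To use this cochain on a foliation, we must know that the choice of $J$
is immaterial in the limit.

\begin{lemma}\label{local}
Let $J'\subset J$ be a compact subinterval, and let
$\Theta'^{\,\ve}_{ij}$ be the cochain formed on $J'$ with the restricted
coordinates. If $f$ is continuous with support in the interior of $J'$,
then $\Theta^\ve_{ij}(f)-\Theta'^{\,\ve}_{ij}(f)\to0$ as $\ve\to0$.
\end{lemma}

\pf Choose a compact interval $J''$ in the interior of $J'$, with
$\supp f$ in the interior of $J''$. We split the integral
(\ref{Theta}), for $J$ and for $J'$, according to whether or not both
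$a$ and $r$ lie in $J''$.

On the part where they do, $q$ and $b$ lie in $J''$ as well. For small
$\ve$ the cutoffs are then unchanged when $p$ is replaced by
$\max(p,J'_-)$ and $c$ by $\min(c,J'_+)$. By the definition of the
atoms, these replacements carry the measures $\alpha^i\beta^j$ of $J$
to those of $J'$. So the two contributions are equal.

On the other part, since $q\in\supp f$, one of the intervals $[a,q]$
and $[q,r]$ has length bounded below in every coordinate. Both are
contained in $[p,r]$ and in $[a,c]$. Thus $x^i_{pr}\,y^i_{ac}$ is
bounded below, and by Lemmas~\ref{integ} and \ref{change}(c) the
measures $\alpha^i\beta^i$ and $\alpha^i\beta^j$ are finite there. The
factors $A^j-A^i$ and $A^j-B^j$ tend to $0$ pointwise. So this part
contributes $o(1)$, for $J$ and for $J'$. \fin

The main result can now be assembled.

\begin{theorem}\label{main}
Any two transverse $C^{1,1}$-structures on the same codimension one
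foliation have the same Godbillon-Vey class. In particular, let $\Fc$
and $\Fc'$ be codimension one foliations of class $C^2$, or of
transverse class $C^{1,1}$, on manifolds $M$ and $M'$. If
$h:M\to M'$ is a homeomorphism taking leaves onto leaves, then
$$
h^*\,\GV(\Fc')=\GV(\Fc)\qquad\hbox{in }H^3(M;\Rb).
$$
\end{theorem}

\pf Real cohomology injects into that of a double cover, so we may
assume the foliation transversely oriented. After a common refinement,
the two structures are given by coordinates $x^i$ and $y^i$ on the same
cover $\{U_i\}$. Changing the sign of a coordinate does not affect
(\ref{u}), so we take them all increasing. Let $u_{ij}$ and $v_{ij}$ be
the two cocycles, and form the sheaf $\Mc^\sharp$ of \S1 with the
structure $\{x^i\}$.

Near a point of $U_i\cap U_j$, choose a small box, and in its
transversal a compact interval $J$ containing the plaque of that point
in its interior. Formula (\ref{Theta}), with $\ve=1/n$, gives a
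sequence of non-atomic measures, hence a germ of section of
$\Mc^\sharp$. By Lemma~\ref{local} this germ does not depend on $J$. So
the germs fit together into a section $\Theta_{ij}$ of $\Mc^\sharp$
over $U_i\cap U_j$. Near a point of $U_i\cap U_j\cap U_k$ we can use
one interval $J$ for all three pairs of indices, and
Proposition~\ref{cob} gives
$$
(\delta\Theta)_{ijk}=\frac{\pi^2}{6}\,
\bigl(u_{jk}\,du_{ij}-v_{jk}\,dv_{ij}\bigr)\qquad\hbox{in }\Mc^\sharp .
$$
By Lemma~\ref{crit} the two Godbillon-Vey classes are equal.

For the second statement, note that a leaf meets a box in countably
many plaques. So $h$ and $h^{-1}$ take small plaques into plaques, and
the transverse coordinates of $\Fc'$ pull back to a second transverse
$C^{1,1}$-structure on $\Fc$. The class of that structure is
$h^*\GV(\Fc')$. \fin

\section{Application to the characteristic map}

We return to the setting of group actions, in which the question was
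raised in the introduction.

Let a discrete group $\Gamma$ act on an oriented one-dimensional
manifold $T$ by orientation preserving homeomorphisms. The homotopy
quotient $T_\Gamma=E\Gamma\times_\Gamma T$ is foliated, in the sense of
\S1, by the images of the sets $E\Gamma\times\{t\}$. Every
$\Gamma$-invariant $C^{1,1}$-structure on $T$ gives a transverse
structure, and so a class $\GV\in H^3(T_\Gamma;\Rb)$. By
Theorem~\ref{main}, this class is the same for all of them.

When $T$ is the circle, the integral of $\GV$ along the fibers of
$T_\Gamma\to B\Gamma$ is, up to a universal factor, the
\emph{Bott-Thurston class} in $H^2(\Gamma;\Rb)$. It is represented by
the cocycle
$$
(g_1,g_2)\longmapsto\int_{S^1}\log(g_1g_2)'\;d\log g_2'
$$
(see \cite{Bo}). We therefore obtain the following.

\begin{corollary}\label{circle}
If two actions of a group on the circle by orientation preserving
$C^2$-diffeomorphisms are conjugate by an orientation preserving
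homeomorphism, then they have the same Bott-Thurston class.
\end{corollary}

For a smooth action, the characteristic map of \cite[\S4]{CM2} is
built in two stages. The first takes the cohomology of the Lie algebra
$\mathfrak a_1$ of formal vector fields on the line to the equivariant
cohomology of the bundle of positive frames. That bundle has
contractible fibers, so this stage is a homomorphism
\begin{equation}\label{char}
H^*(\mathfrak a_1)\longrightarrow H^*(T_\Gamma;\Rb).
\end{equation}
The second stage is Connes' map $\Phi$ from equivariant to cyclic
cohomology. The space $H^*(\mathfrak a_1)$ is spanned by the unit and
by one class of degree $3$, which (\ref{char}) sends to a universal
multiple of $\GV$.

\begin{corollary}\label{hopf}
The homomorphism {\rm(\ref{char})} depends only on the topological
action of $\Gamma$ on $T$, and not on the invariant smooth structure
used to define it.
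\end{corollary}

In particular this holds for the pairings of $\GV$ with homology
classes of $T_\Gamma$, which by Connes' index formula \cite{C} are the
values of the Godbillon-Vey cyclic cocycle on geometric $K$-cycles.

\begin{remark}\label{sharp}
{\rm The regularity assumed in Theorem~\ref{main} is close to optimal.
For a closed surface of negative curvature, the holonomy of the weak
stable foliation of the geodesic flow has its derivative in the Zygmund
class. These foliations have a Godbillon-Vey number, they are all
homeomorphic for a given genus, and the number varies with the metric
(\cite{Mi}, \cite{HK}). The proof shows where the difference lies. In
the Zygmund class the distortion $\kappa(q,t)$ of (\ref{mk}) is
$O(x_{qt})$, but it need not be $o(x_{qt})$ at almost every point. The
terms $O(|\kappa|)$ in the proof of Proposition~\ref{limit} are then of
the same order as the limit being computed.}
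\end{remark}

\end{document}
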